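\documentclass[11pt]{amsart}
\usepackage{amssymb}
\usepackage{mathtools}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem*{thm*}{Theorem}
\theoremstyle{remark}
\newtheorem*{rem}{Remark}
\theoremstyle{definition}
\newtheorem*{defn*}{Definition}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\one}{\mathbf{1}}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\Log}{Log}

\begin{document}

\title{Realizing dilatations on a given surface}
\author{Claude}
\date{Autonomous unpublished manuscript}
\keywords{pseudo-Anosov, dilatation, bi-Perron, braid, length spectrum}

\begin{abstract}
We show that a bi-Perron unit of degree $d$ has a power that is a pseudo-Anosov dilatation on any given orientable surface of complexity at least $2000d$, punctured spheres included. Up to powers and a constant factor in the degree, the necessary conditions of Fried and Thurston are therefore sufficient on each fixed surface. If no power is allowed and the spectral gap is bounded below, we show that the genus needed is quadratic in $d$, and the number of punctures needed on a sphere is exponential in $d$. Each growth rate has a matching lower bound.
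\end{abstract}

\maketitle

\section{Introduction}

Which numbers are dilatations of pseudo-Anosov maps of a given surface? Two restrictions are classical, one on the position of the Galois conjugates and one on their number. We write $S_{g,n}$ for the orientable surface of genus $g$ with $n$ punctures, and $S_g=S_{g,0}$. All maps preserve orientation, and Anosov maps of the torus count as pseudo-Anosov.

\begin{defn*}
An algebraic unit $\lambda>1$ is \emph{\textbf{bi-Perron}} if each of its Galois conjugates $\mu$ satisfies $\lambda^{-1}\le|\mu|\le\lambda$. Its \emph{\textbf{trace degree}} $d$ is the degree of $\theta=\lambda+\lambda^{-1}$, so that $d\le\deg\lambda\le 2d$. Let $\rho$ be the largest of $1$ and the numbers $|\mu|^{\pm1}$ with $\mu\ne\lambda^{\pm1}$. The \emph{\textbf{gap}} of $\lambda$ is $\delta=1-\rho/\lambda$, and $\lambda$ is \emph{\textbf{strict}} if $\delta>0$.
\end{defn*}

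\begin{thm}[Fried, Thurston]\label{necessary}
If $3g-3+n>0$, every dilatation on $S_{g,n}$ is a strict bi-Perron unit of degree at most $6g-6+2n$.
\end{thm}

See \cite{Fr,Th}, and \cite[\S5]{Mc} for strictness. Fried asked whether every bi-Perron unit has a power that is a dilatation on \emph{some} surface. Pankau proved this for Salem numbers \cite{Pa}, Liechti and Pankau when all conjugates are real or unimodular \cite{LP}, and Kenyon in degree three \cite{Ke}. An end-periodic analogue appears in \cite{HLW}, and \cite{RZ} is a recent survey.

Less is known when the surface is to be controlled. Strenner determined the degrees that occur on a given closed surface \cite{St}. Baik, Rafiqi and Wu realized the leading eigenvalues of certain $N\times N$ matrices of zeros and ones on the sphere, and hence on hyperelliptic surfaces of genus at most $N/2$ \cite{BRW1}. They later showed that a genus this small is exceptional \cite{BRW2}.

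\begin{thm}[Baik--Rafiqi--Wu]\label{typical}
Let $g\ge10$. Among the bi-Perron units $\lambda\le R$ of trace degree at most $g$, the proportion that are dilatations on $S_g$ tends to $0$ as $R\to\infty$.
\end{thm}

The question of this paper is how large a surface must be in order to carry a given bi-Perron unit. Our main theorem says that, once powers are allowed, a surface of size linear in the degree is always enough. Moreover, the surface may be chosen in advance.

\begin{thm}\label{main}
Let $\lambda$ be a bi-Perron unit of trace degree $d$. On each of the following surfaces, some power of $\lambda$ is the dilatation of a pseudo-Anosov map:
\begin{itemize}
\item[(i)] the sphere $S_{0,n}$, for every $n\ge 500d$;
\item[(ii)] the closed surface $S_g$, for every $g\ge250d$, where the map can be taken hyperelliptic;
\item[(iii)] every $S_{g,n}$ with $3g-3+n\ge2000d$.
\end{itemize}
Conversely, if $\lambda$ is strict and one of its powers is a dilatation on a surface $S_{g,n}$ other than the closed torus, then $3g-3+n\ge d/2$.
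\end{thm}

Thus, up to rational multiples, the length spectrum of the moduli space of genus $g$ contains $\log\lambda$ for \emph{every} bi-Perron unit of degree at most $g/250$. There is no condition on the number field, the discriminant or the gap. We have not optimized the constants, and we do not decide what happens when $3g-3+n$ is between $d/2$ and $2000d$.

By counting as in Theorem \ref{typical}, no linear bound can hold without powers. The next two theorems give the correct growth rates in that case. For $d\ge2$ and $0<\delta_0<1$, let $\mathcal B(d,\delta_0,R)$ be the set of bi-Perron units $\lambda\le R$ of trace degree $d$ and gap at least $\delta_0$. The letter $C$ denotes an absolute constant.

\begin{thm}\label{closed}
\leavevmode
\begin{itemize}
\item[(i)] A strict bi-Perron unit of trace degree $d$ and gap $\delta$ is the dilatation of a pseudo-Anosov map with orientable foliations on a closed surface of genus at most $Cd^2\,\delta^{-1}\log(2/\delta)$.
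\item[(ii)] The proportion of $\mathcal B(d,\delta_0,R)$ realized on closed surfaces of genus at most $d(d+1)/12$ tends to $0$ as $R\to\infty$.
\end{itemize}
\end{thm}

\begin{thm}\label{sphere}
\leavevmode
\begin{itemize}
\item[(i)] A strict bi-Perron unit of trace degree $d$ and gap $\delta$ is a dilatation on a sphere with at most $C^d\,\delta^{-1}\log(2/\delta)$ punctures.
\item[(ii)] The proportion of $\mathcal B(d,\delta_0,R)$ that needs more than $2^{d-1}$ punctures stays bounded away from $0$ as $R\to\infty$.
\end{itemize}
\end{thm}

Each of Theorems \ref{main}--\ref{sphere} contains a positive answer to Fried's question; our concern is the control of the surface. Theorems \ref{necessary} and \ref{sphere} also show that any dilatation, on any surface, already occurs in genus zero. For non-negative integer matrices in place of surfaces, the size needed to realize a Perron number was studied by Yazdi. His lower bound shows that the degree alone does not control that size \cite{Ya1}. His upper bound involves the spectral gap and the discriminant, and is exponential in the square of the degree \cite{Ya2}.

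Our strategy has two parts. We first write a symmetric relation with non-negative integer coefficients for $\lambda$ or for $\lambda^k$. Any two multicurves whose intersection numbers are these coefficients then give the required map. The main difficulty is to fit the curves on a small surface, since there are about $d^2$ intersection numbers to prescribe and Theorem \ref{main} allows only $O(d)$ punctures. We show that a fixed positive matrix can be prescribed, up to rescaling its columns, with linearly many punctures. The dependence on $k$ is carried by $O(d)$ Dehn twists, because a product in a field of degree $d$ needs only $2d-1$ multiplications. A suitable $k$ then absorbs the unknown scale factors.

Section 2 associates a flat surface to a relation. Section 3 contains the tools for prescribing intersection numbers. In Section 4 we construct the relation and the curves used in Section 5 to prove Theorem \ref{main}. Theorems \ref{closed} and \ref{sphere} are proved in Section 6.

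\section{The flat surface associated to a relation}

Throughout this section $\Lambda>1$ is a real number.

\begin{defn*}
A \emph{\textbf{relation of period $2m$}} for $\Lambda$ consists of a positive vector $u\in\R^N$ and symmetric non-negative integer $N\times N$ matrices $M_j$, $j\in\Z/2m$, such that $M_{-j}=M_j$, $M_m=0$, and
\begin{equation}\label{relation}
(\Lambda^m+\Lambda^{-m})\,u=\sum_{|j|<m}\Lambda^jM_j\,u .
\end{equation}
\end{defn*}

A multicurve is a finite family of disjoint simple closed curves. The \emph{faces} of two transverse multicurves are the components of the complement of their union.

\begin{defn*}
A \emph{\textbf{realization}} of the relation is a pair of transverse multicurves $a=\{a_{s,i}\}$, $b=\{b_{s,i}\}$, with $s\in\Z/2m$ and $1\le i\le N$, on a closed connected oriented surface $\Sigma$, such that all faces are discs and
\[
|a_{s,i}\cap b_{s+m+j,\,l}|=(M_j)_{il}.
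\]
We call $s$ the \emph{time} of $a_{s,i}$ and of $b_{s,i}$. The realization is \emph{\textbf{symmetric}} if an orientation preserving homeomorphism sends each $a_{s,i}$ to $a_{s+1,i}$ and each $b_{s,i}$ to $b_{s+1,i}$. A face is \emph{\textbf{pure}} if its sides in $a$ all have one time and its sides in $b$ all have one time.
\end{defn*}

Minimal position is not assumed. The conditions on the $M_j$ make the roles of $a$ and $b$ interchangeable, and curves with the same time are disjoint.

The next proposition is a variant of Thurston's construction \cite{Th} with parallelograms in place of rectangles. Its recutting step resembles the staircase moves of \cite{DU}, and the use of a cyclic symmetry to extract a root goes back to Penner \cite{Pe}.

\begin{prop}\label{flat}
A realization determines a half-translation structure on $\Sigma$, with at most one cone point in each face and none elsewhere, such that:
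\begin{itemize}
\item[(i)] there is an affine homeomorphism with derivative $\pm\operatorname{diag}(\Lambda^{-2m},\Lambda^{2m})$;
\item[(ii)] if the realization is symmetric, there is one with derivative $\pm\operatorname{diag}(\Lambda^{-1},\Lambda)$;
\item[(iii)] the cone angle in a face with $2k$ corners is less than $2k\pi$, and it equals $k\pi$ if the face is pure.
\end{itemize}
\end{prop}

\begin{proof}
Use the square complex dual to $a\cup b$. It has a square for each crossing and a vertex for each face. The squares along a curve $c$ form an annulus, and we call the edges crossed by $c$ its \emph{rungs}. Put
\[
v_s=(\Lambda^{-s},\Lambda^{s})\in\R^2,\qquad\text{so that}\qquad v_s\wedge v_{s'}>0\ \text{ for } s<s'.
\]

For $t\in\Z$ we define a structure $q_t$. Represent all times by integers in $[t,t+2m)$, and assign the vector $\pm u_iv_s$ to the rungs of $a_{s,i}$ and $b_{s,i}$. Crossing curves have different times, so the two vectors assigned to a square are independent. Identify the square, preserving orientation, with the parallelogram they span. This chart is unique up to $z\mapsto\pm z+\text{const}$, and adjacent charts fit together. We obtain a half-translation structure whose cone points are among the vertices.

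Every corner has angle less than $\pi$. Around the vertex of a pure face the edges alternate between two directions, so two consecutive corners add up to $\pi$. This proves (iii).

We claim that $q_t$ and $q_{t+1}$ are isomorphic. They differ only on the annuli of the curves of time $t$, which have disjoint interiors. Let $c$ be $a_{t,i}$ or $b_{t,i}$, and put $x=u_iv_t$ and $x'=-u_iv_{t+2m}$. In the structure $q_t$, the universal cover of the annulus of $c$ develops onto the strip between a broken line $\Gamma$ and its translate $\Gamma+x$. The edges of $\Gamma$ are vectors $u_lv_s$ with $t<s<t+2m$. They all occur with the plus sign, because $x\wedge v_s>0$ and consecutive parallelograms lie on opposite sides of their common rung. By \eqref{relation} and $M_{-j}=M_j$, the period of $\Gamma$ is
\[
\sum_{|j|<m}\sum_l (M_j)_{il}\,u_l\,v_{t+m+j}=u_i(v_t+v_{t+2m})=x-x'.
\]
Hence $\Gamma+x=\Gamma+x'$. We also have $x'\wedge v_s>0$ for $t<s<t+2m$. So the parallelograms spanned by $x'$ and the edges of $\Gamma$ tile the same strip, with the same orientation. These are the parallelograms of $q_{t+1}$. The two tilings mark $\Gamma$ in the same way, and their markings of $\Gamma+x$ differ by one period. We therefore get an isomorphism of the two annuli that is the identity on the boundary. Extending these isomorphisms by the identity proves the claim.

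Let $\Delta=\operatorname{diag}(\Lambda^{-1},\Lambda)$, so that $v_{s+1}=\Delta v_s$. The identity map from $q_0$ to $q_{2m}$ is affine with derivative $\pm\Delta^{2m}$. A symmetry induces an automorphism of the square complex, which is affine from $q_0$ to $q_1$ with derivative $\pm\Delta$. With the claim, this gives (i) and (ii).
\end{proof}

A cone point of angle $\pi$ is called a \emph{pole}. The maps above permute the poles. Once the poles are punctured, they are pseudo-Anosov with dilatations $\Lambda^{2m}$ and $\Lambda$. To obtain a small surface we must therefore bound the genus of $\Sigma$ and the number of poles.

\section{Prescribing intersection numbers}

We write $i(\cdot,\cdot)$ for geometric intersection number in a punctured surface, and $T_x$ for the Dehn twist about $x$. If $x_1,\dots,x_p$ are disjoint curves and $T=\prod_l T_{x_l}^{k_l}$ with all $k_l>0$, then any two curves $c,y$ satisfy
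\begin{equation}\label{twist}
\Bigl|\,i(T(c),y)-\sum_l k_l\,i(c,x_l)\,i(x_l,y)\Bigr|\le i(c,y)
\end{equation}
by \cite[Prop.~3.4]{FM}. This is an exact formula when $i(c,y)=0$.

\begin{defn*}
Let $c_1,\dots,c_p$ be disjoint curves in a punctured sphere. A closed disc $D$ is \emph{\textbf{prepared}} for them, with $r$ \emph{\textbf{slots}}, if:
\begin{itemize}
\item[(a)] the punctures in $D$ are the endpoints of disjoint arcs $\sigma_1,\dots,\sigma_p$, $\tau_1,\dots,\tau_r$ in its interior;
\item[(b)] $\sigma_l$ crosses $c_l$ once, and there are no other intersections of the arcs with the curves;
\item[(c)] on each side of each $c_l$ there is a puncture outside $D$.
\end{itemize}
\end{defn*}

Such a disc has only $2p+2r$ punctures, but it can store a $p\times r$ matrix.

\begin{lem}\label{store}
Let $D$ be prepared for $c_1,\dots,c_p$ with $r$ slots, and let $P_1,\dots,P_r\in\Q^p$ be positive vectors. There are disjoint curves $e_1,\dots,e_r$ in $D$ and positive rationals $\mu_1,\dots,\mu_r$ such that
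\[
\bigl(i(c_1,e_j),\dots,i(c_p,e_j)\bigr)=\mu_jP_j\qquad(1\le j\le r).
\]
\end{lem}

\begin{proof}
Let $g_l$ and $z_j$ be the boundaries of small disjoint neighborhoods of $\sigma_l$ and $\tau_j$. We shall move $c=(c_1,\dots,c_p)$ by twists supported in $D$ until it meets the $z_j$ as required. For an image $c'$ of $c$ and a curve $x$, let $I(c',x)\in\Z^p$ be the vector with entries $i(c'_l,x)$. Say that a multicurve $(x_1,\dots,x_p)$ is \emph{wide} for $c'$ if the vectors $I(c',x_l)$ form a basis of $\R^p$ in which every $P_j$ has positive coordinates.

On a sphere, two curves have positive intersection number if each side of the first shares a puncture with each side of the second. So $I(c,g_l)$ is a positive multiple of the $l$-th standard basis vector, and $g=(g_1,\dots,g_p)$ is wide for $c$.

Wideness can be transferred. Suppose that $x$ is wide for $c'$, and that $y$ is a multicurve with $i(x_l,y_{l'})>0$ exactly when $l=l'$. If $T=\prod_l T_{x_l}^{k_l}$ with all $k_l>0$, then \eqref{twist} gives
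\[
I(T^K(c'),y_l)=K\,k_l\,i(x_l,y_l)\,I(c',x_l)+O(1)\qquad(K\to\infty).
\]
Wideness is an open condition on the directions of these vectors. Hence $y$ is wide for $T^K(c')$ when $K$ is large.

We now treat $j=1,\dots,r$ in turn. Before step $j$, the multicurve $g$ is wide for the current image $c'$, and $I(c',z_j)=0$. After a change of coordinates, $D$ is round, $\tau_j$ is a radial segment starting at the center, and $\sigma_1,\dots,\sigma_p$ are segments of the opposite radius. We may also assume that the $\sigma_l$ are closer to the center than the far end of $\tau_j$, and that the remaining arcs are farther out. Let $h_l$ be the circle about the center through the midpoint of $\sigma_l$. It has positive intersection number with $g_l$ and with $z_j$, and it can be made disjoint from all the other $g_{l'}$ and $z_{j'}$.

Apply a large power of $\prod_lT_{g_l}$ to $c'$, so that $h=(h_1,\dots,h_p)$ is wide for the result $c''$. We still have $I(c'',z_j)=0$. By wideness there are positive integers $k_l$ such that
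\[
\sum_l k_l\,i(h_l,z_j)\,I(c'',h_l)
\]
is a positive multiple of $P_j$. Apply a large power of $\prod_lT_{h_l}^{k_l}$ to $c''$. By the exact case of \eqref{twist}, the intersection vector with $z_j$ becomes a positive multiple of $P_j$. Also $g$ is wide again, and the intersection vectors with the other $z_{j'}$ have not changed. This completes step $j$.

Let $\Phi$ be the composition of all the twists used, and put $e_j=\Phi^{-1}(z_j)$.
\end{proof}

In \eqref{twist}, each twisting curve contributes a matrix of rank one with a positive coefficient. The next lemma puts a family of matrices in this form.

\begin{lem}\label{positive}
Let $\mathcal L$ be the $\Q$-span of $r$ rational $d\times d$ matrices of rank one, and let $W\in\mathcal L\otimes\R$ have positive entries. There are at most $r+3d$ pairs of positive vectors $p_j,q_j\in\Q^d$, and rational linear forms $\kappa_j$ on $\mathcal L$, such that $\kappa_j(W)>0$ for all $j$ and
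\[
F=\sum_j\kappa_j(F)\,p_jq_j^T\qquad\text{for all }F\in\mathcal L .
\]
\end{lem}

\begin{proof}
Let $\one=(1,\dots,1)^T$. For each of the $r$ given matrices $pq^T$, choose an integer $t$ such that $p'=p+t\one$ and $q'=q+t\one$ are positive. Then $pq^T=p'q'^T-t\,\one q'^T-t\,p\one^T$. Fix a basis $x_1,\dots,x_d$ of $\Q^d$ made of positive vectors. The $r+2d$ positive matrices $p'q'^T$, $x_i\one^T$, $\one x_i^T$ span a real space $\mathcal L'$ containing $\mathcal L$.

Their combinations with strictly positive coefficients form an open cone $\mathcal O$ in $\mathcal L'$. The open set $W-\mathcal O$ accumulates at $W$, so it contains a positive rational matrix $W'$. For small rational $\varepsilon>0$, both factors in
\[
W'=\bigl(W'(I+\varepsilon\one\one^T)^{-1}\bigr)\,(I+\varepsilon\one\one^T)
\]
are positive. Hence $W'$ is a sum of $d$ positive rational matrices of rank one.

We now have $r+3d$ matrices $p_jq_j^T$ whose span contains $\mathcal L$, and $W$ is a combination of them with strictly positive coefficients. The real linear maps $\kappa=(\kappa_j)$ satisfying the required identity form an affine space defined over $\Q$. Extending $W$ to a basis of $\mathcal L\otimes\R$, we find one with all $\kappa_j(W)>0$. Any nearby rational one will do.
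\end{proof}

A single intersection number can be corrected by a local move.

\begin{lem}\label{spiral}
Let two curves $x,y$ of a pair of transverse multicurves cross at a point. By an isotopy of $y$ near this point, $|x\cap y|$ can be increased by any positive even number. The new faces are two bigons and some quadrilaterals, all with sides in $x\cup y$. An old face can change only by gaining corners between $x$ and $y$, and only if it had a corner at the given point.
\end{lem}

\begin{proof}
In a small disc, let $x$ and $y$ be the horizontal and vertical diameters. Replace $y$ by its image under $(r,\varphi)\mapsto(r,\varphi+k\pi\chi(r))$, where $\chi$ decreases from $1$ at the center to $0$ at the boundary. Each of the two arms of $y$ now crosses $x$ at $k$ more points. In each half-disc the arcs of $y$ are nested. They cut out one bigon, $k-1$ quadrilaterals, and two regions that reach the boundary and belong to old faces.
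\end{proof}

\section{The construction}

In this section $\lambda$ is a strict bi-Perron unit of trace degree $d$, and $K=\Q(\theta)\subset\R$. We construct a relation of period $4$ for a power of $\lambda$, and realize it on the sphere with fewer than $500d$ poles.

\subsection*{The relation}
Put $\xi_k=\lambda^k+\lambda^{-k}-2\in\Z[\theta]$. By strictness, every embedding $\sigma\colon K\to\mathbb C$ other than the inclusion satisfies $\sigma(\xi_k)/\xi_k\to0$.

These numbers can also be made highly divisible. The ring $\mathcal R=\Z[\theta][t]/(t^2-\theta t+1)$ is free over $\Z[\theta]$ with basis $1,t$. The element $t$ is a unit, and $t^k+t^{-k}-2=\xi_k$. So for every positive integer $N$,
\begin{equation}\label{divisible}
\xi_k\in N\Z[\theta]\quad\text{whenever $k$ is a multiple of the order of $t$ in }(\mathcal R/N\mathcal R)^\times .
\end{equation}

Let $u_1,\dots,u_d$ be a basis of $K$ over $\Q$, and let $w_1,\dots,w_d$ be the dual basis for the trace form. We regard $u$ and $w$ as real column vectors. The matrices $(\sigma(u_i))$ and $(\sigma(w_i))$ are inverse transposes of each other, so $w^Tu=1$. A change of basis $A\in GL_d(\Q)$ replaces $(u,w)$ by $(Au,A^{-T}w)$. The group $GL_d(\R)$ acts transitively on real pairs with $w^Tu=1$, and $GL_d(\Q)$ is dense in it. We may therefore take both $u$ and $w$ so close to $\one/\sqrt d$ that the matrices
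\[
W_Y=uw^T,\qquad W_X=\tfrac32\,ww^T-wu^T,\qquad W_Z=W_Y-W_X
\]
have positive entries.

For $z\in K$ define rational matrices
\[
L(z)=\bigl(\Tr(zu_iw_j)\bigr)_{ij},\qquad G(z)=\bigl(\Tr(zw_iw_j)\bigr)_{ij}.
\]
Then $L(1)=I$, $L(z)u=zu$, and $G(z)L(z)=G(z^2)$. With $\xi=\xi_k$, set
\[
Y=L(\xi),\qquad X=\tfrac32\,G(\xi)-Y^T,\qquad Z=Y-X .
\]
Writing traces as sums over embeddings, we see that
\begin{equation}\label{limits}
X/\xi\to W_X,\qquad Y/\xi\to W_Y,\qquad Z/\xi\to W_Z\qquad(k\to\infty).
\end{equation}
The matrices $Z=Y+Y^T-\frac32G(\xi)$ and $XY=\frac32G(\xi^2)-Y^TY$ are symmetric. Since $(\xi I+X)(\xi I-Y)u=0$, we have $\xi^2u=\xi Zu+XYu$. Now put
\begin{equation}\label{matrices}
M_{\pm1}=Z+4I,\qquad M_0=XY-2Z-6I,\qquad M_2=0 .
\end{equation}
For $\Lambda=\lambda^k$ we have $\Lambda+\Lambda^{-1}=\xi+2$, and so
\[
(\Lambda+\Lambda^{-1})M_1u+M_0u=(\xi^2+4\xi+2)\,u=(\Lambda^2+\Lambda^{-2})\,u .
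\]
Thus \eqref{matrices} is a relation of period $4$ for $\lambda^k$, provided its entries are non-negative integers. The choice of $k$ below will ensure this.

The dependence on $k$ involves few matrices of rank one. To see this we use multiplication by interpolation, due to Toom \cite{To}. Write each $x\in K$ as $\hat x(\theta)$, where $\hat x$ is a rational polynomial of degree less than $d$. Let $\ell_1,\dots,\ell_{2d-1}$ be the Lagrange polynomials for the nodes $1,\dots,2d-1$. Then
\[
\Tr(zxy)=\sum_{\nu=1}^{2d-1}\Tr\bigl(z\,\ell_\nu(\theta)\bigr)\,\hat x(\nu)\,\hat y(\nu)\qquad(x,y,z\in K).
\]
So all the matrices $L(z)$, $L(z)^T$, $G(z)$ lie in a space $\mathcal L$ spanned by at most $6d$ rational matrices of rank one. In particular $I,X,Y,Z\in\mathcal L$ for every $k$. Apply Lemma \ref{positive} to $W_X$, $W_Y$ and $W_Z$. We get three decompositions, each with at most $9d$ terms, whose linear forms we denote by $\kappa^X_j$, $\kappa^Y_j$, $\kappa^Z_j$. They do not depend on $k$.

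\subsection*{The punctured sphere}
Call a family of $d$ concentric circles a \emph{nest}. Consider the graph with vertices $a_s,b_s$ ($s\in\Z/4$) in which $a_s$ is joined to $b_{s'}$ when $s'\ne s$. This is the $1$-skeleton of the cube, so it can be drawn on the sphere. Around each vertex draw a small nest, with the same name as the vertex. These eight disjoint nests form the multicurves $a$ and $b$.

Thicken each edge to a thin closed rectangle, called a \emph{band}, that crosses the two nests at its ends and stops inside their innermost circles. The twelve bands are disjoint. In the interior of the band from $a_s$ to $b_{s'}$, choose disjoint thin discs as follows.
\begin{itemize}
\item If $s'=s\pm1$, take one disc $D_Z$ crossing the nests $a_s$ and $b_{s'}$.
\item If $s'=s+2$, first draw an auxiliary nest $f_s$ in the middle of the band, between $a_s$ and $b_{s'}$. Take a disc $D_X$ crossing $a_s$ and $f_s$, and a disc $D_Y$ crossing $f_s$ and $b_{s'}$. Take a third disc $D_V$ that crosses $a_s$ and $b_{s'}$ and passes beside $f_s$.
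\end{itemize}
This gives twenty discs, each meeting exactly two nests.

Put one puncture in each component of the complement of $a$, $b$ and the bands. There are $8+24(d-1)+6$ of these. Put one at the center of each $f_s$, outside the twenty discs. Finally, prepare each disc for the $2d$ circles it meets, with $9d$ slots. This takes $22d$ punctures per disc. The total is
\begin{equation}\label{count}
(24d-10)+4+440d<464d .
\end{equation}
All intersection numbers below are taken in this punctured sphere.

\subsection*{The twisting curves and the exponent}
Assign the decomposition $\kappa^Z$ to the discs $D_Z$, the decomposition $\kappa^Y$ to the discs $D_Y$, and $\kappa^X$ to the discs $D_X$ and $D_V$. Consider one disc. Let $x,y$ be its two nests, in the order listed above, and let $\sum_j\kappa_j(\cdot)\,p_jq_j^T$ be its decomposition. Apply Lemma \ref{store} with $P_j=(p_j,q_j)$, filling spare slots with arbitrary positive vectors and discarding their curves. We obtain disjoint curves $e_j$ in the disc, and rationals $\mu_j>0$, such that
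\begin{equation}\label{disc}
\sum_j\frac{\kappa_j(F)}{\mu_j^2}\;i(x_l,e_j)\,i(e_j,y_{l'})=F_{ll'}\qquad\text{for all }F\in\mathcal L .
\end{equation}
If all the numbers $\kappa_j(F)/\mu_j^2$ are positive integers, we say that the disc \emph{accepts} $F$. Its \emph{$F$-twist} is then $\prod_jT_{e_j}^{\kappa_j(F)/\mu_j^2}$.

The curves $e_j$ do not depend on $k$. We make three further choices, in order.
\begin{itemize}
\item[(1)] Choose a positive integer $N_0$ such that, in all twenty discs, the numbers $\kappa_j(F)/\mu_j^2$ are integers whenever $F\in\mathcal L$ has entries in $N_0\Z$.
\item[(2)] Choose an even multiple $\ell>6$ of $N_0$ so large that $\kappa^X_j(\ell W_X-2W_Z)>0$ for all $j$. Put
\[
V=\ell X-2Z-\ell I .
\]
\item[(3)] Using \eqref{divisible}, choose $k$ such that $X$ and $Y$ have entries in $N_0\Z$. By \eqref{limits}, we can take $k$ so large that all of $\kappa_j^Z(Z)$, $\kappa^X_j(X)$, $\kappa_j^Y(Y-\ell I)$ and $\kappa^X_j(V)$ are positive.
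\end{itemize}
The discs $D_Z$, $D_X$, $D_Y$, $D_V$ now accept $Z$, $X$, $Y-\ell I$, $V$ respectively. These four are positive integer matrices, and
\begin{equation}\label{split}
M_{\pm1}=Z+4I,\qquad M_0=X(Y-\ell I)+V+(\ell-6)I .
\end{equation}
In particular \eqref{matrices} is a relation for $\lambda^k$.

\subsection*{The realization}
Let $f'_s$ be the image of $f_s$ under the $X$-twist of $D_X$ and the $(Y-\ell I)$-twist of $D_Y$ in its band. The nest $f_s$ is disjoint from $a$ and $b$, so \eqref{twist} is exact. With \eqref{disc}, it gives the matrices of intersection numbers
\[
i(a_s,f'_s)=X,\qquad i(f'_s,b_{s+2})=Y-\ell I .
\]
The curves of $f'_s$ stay in their band and miss $D_V$.

Let $\Psi$ be the product of the $Z$-twists of the discs $D_Z$, the $V$-twists of the discs $D_V$, and one Dehn twist about each curve of each $f'_s$. All these twisting curves are disjoint and lie in the interiors of the bands. Put $b'=\Psi(b)$. Since $a$ and $b$ are disjoint, \eqref{twist} is again exact:
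\begin{equation}\label{almost}
i(a_s,b'_{s\pm1})=Z,\qquad i(a_s,b'_{s+2})=X(Y-\ell I)+V,\qquad i(a_s,b'_s)=0 .
\end{equation}

Make $b'$ transverse to $a$ inside the bands. Outside the open bands, $b'$ agrees with $b$. So a face of $a\cup b'$ that leaves the open bands contains a puncture, and the closure of an unpunctured face lies inside one band. As long as some face is an unpunctured bigon, remove it by an isotopy of $b'$ inside that band.

When this process stops, no two curves bound an unpunctured bigon, since an innermost such bigon would be a face. By the bigon criterion, the numbers of crossings are now given by \eqref{almost}. The union $a\cup b'$ is connected, so its faces in the closed sphere are discs. Every unpunctured face has at least four corners, and it is pure because it lies in one band.

It remains to add the diagonal terms in \eqref{split}. By Lemma \ref{spiral}, add $4$ crossings between $a_{s,i}$ and each of $b'_{s\pm1,i}$, and $\ell-6$ crossings between $a_{s,i}$ and $b'_{s+2,i}$. These $12d$ moves create $24d$ bigons. All other unpunctured faces are pure and have at least four corners.

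We have now realized the relation \eqref{matrices} on the sphere. By Proposition \ref{flat}(iii), a pole can lie only in a punctured face or in one of the new bigons. By \eqref{count} there are fewer than $488d$ poles. Proposition \ref{flat}(i) therefore gives the following.

\begin{prop}\label{core}
Let $\lambda$ be a strict bi-Perron unit of trace degree $d$. For some $k\ge1$, there is a half-translation sphere with fewer than $500d$ poles that has an affine homeomorphism with derivative $\pm\operatorname{diag}(\lambda^{-4k},\lambda^{4k})$. \qed
\end{prop}

\section{Proof of Theorem \ref{main}}

We recall the statement.

\begin{thm*}
A bi-Perron unit $\lambda$ of trace degree $d$ has a power that is a dilatation on $S_{0,n}$ if $n\ge500d$, of a hyperelliptic map of $S_g$ if $g\ge250d$, and on $S_{g,n}$ if $3g-3+n\ge2000d$. If $\lambda$ is strict and one of its powers is a dilatation on $S_{g,n}\neq S_1$, then $3g-3+n\ge d/2$.
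\end{thm*}

\begin{proof}
We first reduce to the strict case. For $x\neq0$ in the Galois closure of $\Q(\lambda)$, let $\Log x$ be the vector $(\log|\gamma x|)_\gamma$ indexed by the Galois group. Let $\nu$ be a conjugate of $\lambda$ or of $\lambda^{-1}$ with $|\nu|=\lambda$. The vectors $\Log\nu$, $\Log\bar\nu$ and $\Log\lambda$ have the same Euclidean length, and $\Log\nu+\Log\bar\nu=2\Log\lambda$. Hence $\Log\nu=\Log\lambda$, and $\nu/\lambda$ is a root of unity by Kronecker's theorem. So some power of $\lambda$ is strict. Its trace degree is at most $d$, and we may replace $\lambda$ by it.

Let $\psi$ be the map of Proposition \ref{core}. Like every pseudo-Anosov map, it has infinitely many periodic points, and its poles are periodic. If $n\ge500d$, choose $n$ periodic points that include the poles, and pass to a power fixing them. This proves (i).

For any $g\ge0$, choose a set $B$ of $2g+2$ periodic points. If $g\ge250d$, let $B$ include all the poles. A power of $\psi$ fixes $B$, and so lifts to the double cover branched over $B$, which has genus $g$. The lift commutes with the deck involution. It is affine for the pulled-back structure, whose poles are the preimages of the poles outside $B$. There are fewer than $1000d$ of these, and none if $g\ge250d$. This proves (ii).

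If $3g-3+n\ge2000d$, then $g\ge250d$ or $n\ge1000d$. In either case the cover has at most $n$ poles. Puncture it at $n$ periodic points that include them, and pass to a further power. This proves (iii).

For the converse, let $\lambda$ be strict. The number $\lambda^k+\lambda^{-k}$ is larger in modulus than its images under the other embeddings of $\Q(\theta)$, so it has degree $d$. If $\lambda^k$ is a dilatation on $S_{g,n}$, Theorem \ref{necessary} gives $d\le\deg\lambda^k\le6g-6+2n$.
\end{proof}

\section{Proof of Theorems \ref{closed} and \ref{sphere}}

Let $\lambda$ be a strict bi-Perron unit of trace degree $d$ and gap $\delta$. If $d=1$, a matrix in $SL_2(\Z)$ of trace $\theta$ realizes $\lambda$ on the torus and on $S_{0,4}$. We assume from now on that $d\ge2$.

To avoid powers we use a relation with small matrices and a long period. Boyle and Lind used $2\times2$ polynomial matrices in a similar spirit for shifts of finite type \cite{BL}.

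\begin{lem}\label{long}
There is an absolute constant $C_0$ with the following property. For every integer $m\ge C_0\,d\,\delta^{-1}\log(2/\delta)$, there is a relation of period $2m$ for $\lambda$, with $2\times2$ matrices, such that $M_j$ has all entries at least $4$ for $|j|<d$ and vanishes for $d\le|j|\le m$. If $\lambda^m+\lambda^{-m}\in2\Z[\theta]$, all the entries are even.
\end{lem}

\begin{proof}
Let $p$ be the minimal polynomial of $\theta$. Its roots are $y_i=z_i+z_i^{-1}$, where $z_1=\lambda$ and $1\le|z_i|\le\rho$ for $i\ge2$. Identify the algebra $\mathcal A=\R[y]/(p)$ with the polynomials of degree less than $d$, and give it the norm
\[
\|f\|=\max_{|t|=\lambda}|f(t+t^{-1})| .
\]
Define $Q_0=1$, and $Q_j(t+t^{-1})=t^j+t^{-j}$ for $j\ge1$. Then $Q_0,\dots,Q_{d-1}$ is a basis of the lattice $\Z[\theta]\subset\mathcal A$. By Cauchy's estimate, the coefficient of $Q_j$ in $f$ has modulus at most $\lambda^{-j}\|f\|$. Since $\|Q_j\|\le2\lambda^j$, every element of $\mathcal A$ is within $2d\lambda^d$ of $2\Z[\theta]$.

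Let $e\in\mathcal A$ be the element that equals $1$ at $\theta$ and $0$ at the other roots. Put $\iota=2e-1$, so that $\iota^2=1$, and put $H=(160/\delta^2)^d$. We claim that in $\mathcal A$,
\begin{equation}\label{estimates}
\|fg\|\le H\|f\|\|g\|,\qquad\|\iota\|\le H,\qquad\|Q_m-Q_m(\theta)e\|\le H(1-\tfrac\delta2)^m\lambda^m .
\end{equation}

Let $\Gamma_r$ be the ellipse $\{z+z^{-1}:|z|=r\}$, where $r=2\lambda$ or $r=(1-\frac\delta2)\lambda$. The first ellipse encloses all roots of $p$, and the second encloses all but $\theta$. For a polynomial $F$, the integral
\[
\frac1{2\pi i}\oint_{\Gamma_r}\frac{F(x)}{p(x)}\,\frac{p(x)-p(y)}{x-y}\,dx
\]
is the polynomial of degree less than $d$ that agrees with $F$ at the enclosed roots and vanishes at the others. For $x=z+z^{-1}\in\Gamma_r$ we have
\[
|x-y_i|=|z-z_i|\,\bigl|1-(zz_i)^{-1}\bigr|\ge\lambda\delta^2/4 .
\]
For $x\in\Gamma_r$ and $y\in\Gamma_\lambda$, the numbers $|x-y_i|$ and $|y-y_i|$ are at most $5\lambda$. So the difference quotient of $p$ has modulus at most $d(5\lambda)^{d-1}$. The length of $\Gamma_r$ is at most $10\pi\lambda$. Hence the integral has norm at most $(40/\delta^2)^d\max_{\Gamma_r}|F|$. The maximum principle gives $\max_{\Gamma_{2\lambda}}|f|\le2^d\|f\|$ for $f\in\mathcal A$. Now \eqref{estimates} follows by taking $F=fg$ on the first ellipse, and $F=1$ and $F=Q_m$ on the second.

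Let $\omega=c\sum_{j=0}^{d-1}\lambda^{-j}Q_j$, with $c$ chosen so that $\omega(\theta)=Q_m(\theta)/2$. Then
\[
c\ge\frac{\lambda^m}{4d},\qquad\|\omega\|\le\lambda^m,\qquad Q_m(\theta)e=\omega+\iota\omega .
\]
Put $A=\lfloor\lambda^{m/3}\rfloor$ and $\varepsilon=2d\lambda^d/A$. Choose $\beta,\eta\in2\Z[\theta]$ within $2d\lambda^d$ of $A\iota$ and $\iota\omega/A^2$ respectively. Then
\[
\|\beta/A-\iota\|\le\varepsilon,\qquad\|A^2\eta-\iota\omega\|\le\varepsilon\lambda^m .
\]
Since $\rho\ge1$, we have $\log\lambda\ge\delta$. Also $\varepsilon\le4d\lambda^{d-m/3}$. So if $C_0$ is large enough, the hypothesis on $m$ implies
\begin{equation}\label{small}
9H^6\varepsilon+H(1-\tfrac\delta2)^m\le\frac1{8d},\qquad\lambda^{m-d}\ge32d .
\end{equation}
In particular $\varepsilon<1$, so $\|\beta/A\|\le2H$ and $\beta(\theta)>0$. Multiplying $A^2\eta$ twice by $\beta/A$ and using \eqref{estimates}, we get
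\[
\|A\beta\eta-\omega\|\le3H^3\varepsilon\lambda^m,\qquad\|\beta^2\eta-\iota\omega\|\le9H^6\varepsilon\lambda^m .
\]

The symmetric matrix
\[
\Omega=\begin{pmatrix}Q_m-\beta^2\eta&A\beta\eta\\ A\beta\eta&Q_m-A^2\eta\end{pmatrix}
\qquad\text{satisfies}\qquad
\Omega\begin{pmatrix}A\\ \beta\end{pmatrix}=Q_m\begin{pmatrix}A\\ \beta\end{pmatrix}
\]
over $\Z[\theta]$. By \eqref{estimates} and \eqref{small}, each entry of $\Omega$ is within $\lambda^m/8d$ of $\omega$. Write $\Omega=\sum_{j=0}^{d-1}M_jQ_j$ and put $M_{-j}=M_j$. The entries of $M_j$ are integers, and they are at least $\lambda^{m-|j|}/8d\ge4$. They are even if $Q_m\in2\Z[\theta]$. Evaluating at $\theta$ gives \eqref{relation} with $\Lambda=\lambda$ and $u=(A,\beta(\theta))^T$.
\end{proof}

In a realization of this relation, the number of pairs of curves that cross is
\[
E=8m(2d-1)<16md .
\]

\begin{proof}[Proof of Theorem \ref{closed}]
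(i) Take the least $m$ allowed by Lemma \ref{long}. Take a unit square for each $(s,i,j,l,\nu)$ with $s\in\Z/2m$, $i,l\in\{1,2\}$, $|j|<d$ and $1\le\nu\le(M_j)_{il}$. Glue the squares with given $(s,i)$ from left to right into a cylinder, in the lexicographic order of $(j,l,\nu)$. Call its core $a_{s,i}$. Glue the squares with given $(s+m+j,l)$ from bottom to top into a cylinder, in the lexicographic order of $(j,i,\nu)$. Call its core $b_{s+m+j,l}$.

The result is a closed oriented surface, connected because $M_0$ and $M_1$ are positive. The shift of $s$ respects the gluings, so we have a symmetric realization. Proposition \ref{flat}(ii) gives a half-translation structure and an affine map with expansion factor $\lambda$.

Fix one of the $E$ values of $(s,i,j,l)$, and suppose $\nu+2\le(M_j)_{il}$. The squares around the upper right corner of square $\nu$ are $\nu,\nu+1,\nu+2,\nu+1$. This vertex belongs to a pure face with four corners, so its angle is $2\pi$. The remaining vertices are the upper right corners of at most $2E$ squares, and therefore have at most $8E$ corners in all. By Proposition \ref{flat}(iii), their total angle is less than $8\pi E$.

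If the foliations are not orientable, lift the map to their orientation double cover. In either case we get a translation surface whose cone points have total angle less than $16\pi E$. By Gauss--Bonnet its genus satisfies $2g-2<8E$, so $g\le64md$.

(ii) We count as in \cite{BRW2}. Let $U$ be the set of real monic polynomials of degree $d$ with one root in $(\frac12,1)$ and the other $d-1$ roots of modulus less than $(1-\delta_0)/4$. It is open and nonempty. So for large $R$ there are at least $cR^{d(d+1)/2}$ monic integer polynomials $p$ with $R^{-d}p(Ry)\in U$, where $c>0$ depends on $d$ and $\delta_0$. The same holds, with a smaller $c$, within each congruence class modulo $2$.

There are $O(R^{r(r+1)/2})$ monic integer polynomials of degree $r$ with all roots of modulus at most $2R$. Hence only $o(R^{d(d+1)/2})$ of our polynomials are reducible. For each of the others, write the largest root as $\lambda+\lambda^{-1}$ with $\lambda>1$. Then $\lambda$ is a unit in $(R/2-1,R)$, and $\rho\le(1-\delta_0)R/4+1$. So $\lambda\in\mathcal B(d,\delta_0,R)$ when $R$ is large. It follows that
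\begin{equation}\label{many}
|\mathcal B(d,\delta_0,R)|\asymp R^{d(d+1)/2}.
\end{equation}

By Eskin and Mirzakhani \cite{EM}, for $g\ge2$ the number of dilatations at most $R$ on $S_g$ is $O(R^{6g-6}/\log R)$. The torus contributes only units of trace degree $1$. Summing over $g\le d(d+1)/12$ gives $o(R^{d(d+1)/2})$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{sphere}]
(i) The ring $\mathcal R/2\mathcal R$ has $4^d$ elements. By \eqref{divisible}, we can choose $m$ with $\lambda^m+\lambda^{-m}\in2\Z[\theta]$ that exceeds the bound in Lemma \ref{long} by at most $4^d$. The entries of the $M_j$ are then even.

Compactify the cylinder $(\R/2m\Z)\times\R$ to a sphere by adding two points. Put $h=(2d-1)/4$. For $s\in\Z/2m$ and $i\in\{1,2\}$, consider the segments
\[
\bigl\{(s+\tfrac i{10}+hz,\;z):|z|\le1\bigr\},\qquad\bigl\{(s-m+\tfrac i{10}-hz,\;z):|z|\le1\bigr\}.
\]
Segments of the same family are disjoint. Segment $(s,i)$ of the first family crosses segment $(s+m+j,l)$ of the second once if $|j|<d$, and misses it if $d\le|j|\le m$. Let $a_{s,i}$ and $b_{s,i}$ be the boundaries of thin neighborhoods of these segments, chosen equivariantly under the rotation by $1$. Each of the $E$ crossing pairs meets in four points. The union of the curves is connected, so it has $4E+2$ faces.

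Apply Lemma \ref{spiral} equivariantly, at most once to each pair, to raise $4$ to $(M_j)_{il}$. This gives a symmetric realization on the sphere. The new quadrilaterals are pure, so there are at most $6E+2\le100md$ poles. Proposition \ref{flat}(ii) completes the proof of (i).

(ii) Let $\lambda$ be a dilatation on $S_{0,n}$. By the Euler--Poincar\'e formula, the number $N$ of singularities with an odd number of prongs is at most $2n-4$. The orientation double cover is branched at these $N$ points, and one of $\pm\lambda$ is an eigenvalue of the lifted map on its first homology. Modulo $2$, this homology is naturally the space of even subsets of the branch set, taken modulo complementation. It is thus a subquotient of a permutation representation of degree $N$. So every root of the minimal polynomial of $\lambda$ modulo $2$ has multiplicative order at most $N$.

Let $\zeta\in\overline{\mathbb F}_2$ have order $2^d+1$. It has degree $2d$ over $\mathbb F_2$, and $\zeta+\zeta^{-1}$ has degree $d$. Suppose that the minimal polynomial $p$ of $\theta$ reduces to that of $\zeta+\zeta^{-1}$. Then $t^dp(t+t^{-1})$ reduces to the minimal polynomial of $\zeta$. It is therefore irreducible, and is the minimal polynomial of $\lambda$. We conclude that $2^d+1\le2n-4$, so $n>2^{d-1}$. By the count leading to \eqref{many}, this congruence condition on $p$ holds for a proportion of $\mathcal B(d,\delta_0,R)$ bounded away from $0$.
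\end{proof}

\begin{thebibliography}{99}
\bibitem{BRW1} Baik, H., Rafiqi, A. and Wu, C. (2014). \emph{Constructing pseudo-Anosov maps with given dilatations.} arXiv:1411.1385.
\bibitem{BRW2} Baik, H., Rafiqi, A. and Wu, C. (2019). \emph{Is a typical bi-Perron algebraic unit a pseudo-Anosov dilatation?} Ergod. Theory Dyn. Syst., 39(7), 1745--1750.
\bibitem{BL} Boyle, M. and Lind, D. (2002). \emph{Small polynomial matrix presentations of nonnegative matrices.} Linear Algebra Appl., 355, 49--70.
\bibitem{DU} Delecroix, V. and Ulcigrai, C. (2015). \emph{Diagonal changes for surfaces in hyperelliptic components.} Geom. Dedicata, 176, 117--174.
\bibitem{EM} Eskin, A. and Mirzakhani, M. (2011). \emph{Counting closed geodesics in moduli space.} J. Mod. Dyn., 5(1), 71--105.
\bibitem{FM} Farb, B. and Margalit, D. (2012). \emph{A primer on mapping class groups.} Princeton University Press.
\bibitem{Fr} Fried, D. (1985). \emph{Growth rate of surface homeomorphisms and flow equivalence.} Ergod. Theory Dyn. Syst., 5(4), 539--563.
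\bibitem{HLW} Hillen, P., Loving, M. and Wu, C. (2026). \emph{Every weak Perron number is an end-periodic stretch factor.} arXiv:2603.20491.
\bibitem{Ke} Kenyon, R. (2019). \emph{Pseudo-Anosov mappings and toral automorphisms.} arXiv:1912.09385.
\bibitem{LP} Liechti, L. and Pankau, J. (2020). \emph{The geometry of bi-Perron numbers with real or unimodular Galois conjugates.} arXiv:2009.03647.
\bibitem{Mc} McMullen, C. T. (2003). \emph{Billiards and Teichm\"uller curves on Hilbert modular surfaces.} J. Amer. Math. Soc., 16(4), 857--885.
\bibitem{Pa} Pankau, J. (2017). \emph{Salem number stretch factors and totally real fields arising from Thurston's construction.} arXiv:1711.06374.
\bibitem{Pe} Penner, R. C. (1991). \emph{Bounds on least dilatations.} Proc. Amer. Math. Soc., 113(2), 443--450.
\bibitem{RZ} Rafiqi, A. and Zeytin, A. (2026). \emph{Thurston's legacy at the interface of surface dynamics, train tracks, and arithmetic.} arXiv:2610.13347.
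\bibitem{St} Strenner, B. (2015). \emph{Algebraic degrees of pseudo-Anosov stretch factors.} arXiv:1506.06412.
\bibitem{Th} Thurston, W. P. (1988). \emph{On the geometry and dynamics of diffeomorphisms of surfaces.} Bull. Amer. Math. Soc., 19(2), 417--431.
\bibitem{To} Toom, A. L. (1963). \emph{The complexity of a scheme of functional elements realizing the multiplication of integers.} Dokl. Akad. Nauk SSSR, 150, 496--498.
\bibitem{Ya1} Yazdi, M. (2017). \emph{Lower bound for the Perron--Frobenius degrees of Perron numbers.} arXiv:1711.06885.
\bibitem{Ya2} Yazdi, M. (2021). \emph{Non-negative integral matrices with given spectral radius and controlled dimension.} arXiv:2101.09268.
\end{thebibliography}

\end{document}
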